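\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newenvironment{rmk}{\medskip\noindent{\bf Remark.} \it}{\par\medskip}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\El}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\sca}[1]{\langle #1\rangle}

\begin{document}

\title{Fourier restriction to convex hypersurfaces and affine surface area.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Affine surface area is the natural measure for restricting the Fourier transform to a hypersurface whose curvature may degenerate.
In the plane, Sj\"olin's theorem gives an affine invariant restriction inequality for $1\le p<4/3$, with one constant for all convex curves.
We prove the corresponding inequality for all convex hypersurfaces in $\R^n$, $n\ge 4$, including the endpoint $p=4/3$.
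No smoothness, finite type or multiplicity assumption is made.
We deduce a sumset form of the affine isoperimetric inequality, and we characterize the measures on a convex hypersurface for which the restriction inequality holds.
\end{abstract}

\section{Introduction.}

We begin by recalling the restriction theorem of Stein and Tomas \cite{Tomas}. If $S$ is a compact smooth hypersurface in $\R^n$ whose Gauss curvature $\kappa_S$ does not vanish, then
\[
\|\widehat g\|_{L^2(S)}\le C_S\,\|g\|_{L^p(\R^n)},\qquad 1\le p\le \frac{2(n+1)}{n+3}.
\]
The constant depends on $S$, and the endpoint inequality fails as soon as the curvature vanishes somewhere \cite{IL}. It is then natural to replace surface measure by the affine surface area measure
\[
d\sigma_S=\kappa_S^{\frac1{n+1}}\,d\mathcal H^{n-1}.
\]
A linear map $L$ multiplies this measure by $|\det L|^{\frac{n-1}{n+1}}$. Hence the inequality
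\begin{equation}\label{restriction}
\|\widehat g\|_{L^q(\sigma_S)}\le C\,\|g\|_{L^p(\R^n)},\qquad q=\frac{n-1}{n+1}\,p',
\end{equation}
is affine invariant, and for no other value of $q$ can the constant be independent of $S$. Here $p'$ is the exponent conjugate to $p$.

Sj\"olin \cite{Sjolin} proved that for $n=2$ and $1\le p<4/3$, inequality \eqref{restriction} holds with the same constant for all $C^2$ convex curves. Fraccaroli \cite{Fraccaroli} removed the smoothness assumption. Carbery and Ziesler \cite{CZ} showed that for $n\ge3$ there is no such universal theorem for hypersurfaces of non-negative Gauss curvature. They also observed that restriction with respect to $\sigma_S$ implies the affine isoperimetric inequality, up to a constant. The latter holds for every convex body, and this raised the question whether Sj\"olin's theorem extends to convex hypersurfaces (see also \cite{AS}). We answer it as follows. By a convex hypersurface we mean the boundary of a closed convex set with non-empty interior, and $\kappa_S$ is its generalized Gauss curvature.

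\begin{theo}\label{main}
Let $n\ge4$, $1\le p\le 4/3$ and $q=\frac{n-1}{n+1}p'$. There is a constant $C$, depending only on $n$, such that for every convex hypersurface $S\subset\R^n$ and every $g\in L^1(\R^n)\cap L^p(\R^n)$,
\[
\|\widehat g\|_{L^q(\sigma_S)}\le C\,\|g\|_{L^p(\R^n)}.
\]
\end{theo}

Earlier results in higher dimension concern special classes. Surfaces of revolution are treated in \cite{Oberlin04,AS,CKZ,Shayya,Stovall}. Li \cite{Li} obtained estimates for smooth surfaces in $\R^3$ with an arbitrarily small loss in the power of the curvature. Lee and Oh \cite{LeeOh} reached the Stein--Tomas exponent for analytic convex hypersurfaces of finite type in $\R^3$ and $\R^4$, with constants depending on the hypersurface. Closest to Theorem \ref{main} is the work of Oberlin \cite{Oberlin00,Oberlin12}. For the graph of a function $\varphi$, he proved an $L^4$ extension estimate for characteristic functions, under a bound on the generic multiplicity of maps such as
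\[
x\longmapsto\big(\varphi(x+h_i)-\varphi(x)\big)_{1\le i\le n-1}.
\]
Convexity does not provide such a bound. To our knowledge, for $n\ge 4$ no inequality \eqref{restriction} with $p>1$ has been published for the class of all convex hypersurfaces. It is conjectured that \eqref{restriction} holds up to the Stein--Tomas exponent, which exceeds $4/3$ when $n\ge4$. We do not prove this stronger statement.

The idea of the proof comes from the paper of Caglar, Fradelizi, Gu\'edon, Lehec, Sch\"utt and Werner \cite{CFGLSW}. They make the substitution $y=\nabla\psi(x)$ for an arbitrary convex function $\psi$, by means of a theorem of McCann. This gives them a duality relation for functional affine surface areas and, with H\"older's inequality, the associated isoperimetric inequalities. In Section \ref{sec:change} we use the substitution twice. The first use is their duality, which transfers $\sigma_S$ to the space of normals. The second concerns a convex function of $n(n-1)$ variables whose gradient is Oberlin's map. It replaces the multiplicity hypothesis, at the price of keeping only those simplices of normals which contain a prescribed point.

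Section \ref{sec:selection} shows that this point can be chosen so that the price is small. In Section \ref{sec:restriction} we deduce a convolution inequality, Theorem \ref{conv}, then Theorem \ref{main} and its geometric consequences.

\subsection{Notations}
Throughout, $d=n-1\ge2$. The letters $c,C$ denote positive constants which depend only on $d$, unless a subscript indicates otherwise. We write $|A|$ for the Lebesgue measure of a set and $[\,\cdot\,]$ for the convex hull. The Fourier transform of a finite measure is $\widehat\mu(x)=\int e^{-2\pi i\sca{x,z}}d\mu(z)$, and $\widetilde\mu(D)=\overline{\mu(-D)}$.

Let $\Psi\colon\R^m\to\R\cup\{+\infty\}$ be convex, with Legendre transform $\Psi^*$. We denote by $X_\Psi$ the set of interior points of its domain at which $\Psi$ has a second order expansion with invertible Hessian. We use McCann's theorem \cite[Corollary 4.3 and Proposition A.1]{McCann} in the form given in \cite{CFGLSW}. The map $\nabla\Psi$ is a bijection from $X_\Psi$ onto $X_{\Psi^*}$ with inverse $\nabla\Psi^*$, the Hessians at corresponding points are inverse to each other, and for every Borel function $G\ge0$,
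\begin{equation}\label{mccann}
\int_{X_\Psi}G(\nabla\Psi(u))\,\det\nabla^2\Psi(u)\,du=\int_{X_{\Psi^*}}G(z)\,dz.
\end{equation}

\section{A change of variable for simplices of normals.}\label{sec:change}

\subsection{The dual form of affine surface area.}
On the graph of a convex function $\varphi$ of $d$ variables, the affine surface area measure $\sigma$ is given by
\[
\int F\,d\sigma=\int F(x,\varphi(x))\,\big(\det\nabla^2\varphi(x)\big)^{\frac1{d+2}}\,dx,
\]
where we integrate over the interior of the domain. Almost every point of a convex hypersurface has a unique normal. Such a point lies on one of the $2n$ graphs obtained by viewing the hypersurface from the directions $\pm e_1,\dots,\pm e_n$. So it is enough to prove Theorem \ref{main} for graphs.

By monotone convergence, we may also replace $\varphi$ by its restriction to a convex body inside the interior of its domain. We assume from now on that this has been done. Then $\sigma$ is finite, $\psi=\varphi^*$ is finite on $\R^d$, and $X_\psi$ is bounded. For $v\in X_\psi$ put
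\[
P(v)=\big(\nabla\psi(v),\ \sca{v,\nabla\psi(v)}-\psi(v)\big),\qquad f(v)=\det\nabla^2\psi(v).
\]
Thus $P(v)$ is the point of the graph of $\varphi$ with slope $v$. Formula \eqref{mccann} for $\psi$ gives
\begin{equation}\label{dual}
\int F\,d\sigma=\int_{X_\psi}F(P(v))\,d\omega(v),\qquad d\omega=f^{\frac{d+1}{d+2}}\,dv.
\end{equation}
This is the duality between the exponents $\lambda$ and $1-\lambda$ of \cite[Theorem 2]{CFGLSW}, with $\lambda=\frac1{d+2}$. For convex bodies, see also Hug \cite{Hug}.

\subsection{Inscribed translates of a simplex.}
For $v=(v_0,\dots,v_d)\in(\R^d)^{d+1}$ we write $T=[v_0,\dots,v_d]$.

\begin{lem}\label{star}
For every $y\in\R^d$ and every Borel set $D\subset\R^n$,
\[
\int_{X_\psi^{d+1}}\one_T(y)\,|T|\ \prod_{i=1}^d\one_D\big(P(v_i)-P(v_0)\big)\ \prod_{i=0}^d f(v_i)\,dv\ \le\ |D|^d.
\]
\end{lem}

\begin{proof}
Define $h$ on the open lower half-space of $\R^n$ by $h\big(t(w,-1)\big)=t\psi(w)$ for $t>0$ and $w\in\R^d$. This function is convex. Let $w\in X_\psi$ and $u=t(w,-1)$, and write an increment of $u$ as $\dot u=\dot t\,(w,-1)+t\,(\dot w,0)$. Then $u+\dot u=(t+\dot t)(w',-1)$ with $w'=w+t\dot w/(t+\dot t)$, so the expansion of $\psi$ at $w$ gives
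\begin{equation}\label{expansion}
h(u+\dot u)=h(u)+\sca{P(w),\dot u}+\tfrac t2\sca{\nabla^2\psi(w)\dot w,\dot w}+o(|\dot u|^2).
\end{equation}
Put $\zeta=(y,-1)$ and consider the convex function on $\R^{nd}$
\[
\Psi(u_1,\dots,u_d)=\sum_{i=0}^d h(u_i),\qquad u_0=\zeta-u_1-\dots-u_d.
\]
Its value is $+\infty$ unless all the $u_i$ belong to the open lower half-space.

The set of $v$ with $y\in\partial T$ is negligible. Let $U$ be the open set of $v$ such that $y$ is interior to $T$. For $v\in U$, let $t_0,\dots,t_d>0$ be the barycentric coordinates of $y$ in $T$, and put
\[
u_i=t_i(v_i,-1),\qquad \Theta(v)=(u_1,\dots,u_d).
\]
Since $\sum_{i=0}^d u_i=\zeta$, the smooth map $\Theta$ is injective.

To compute its absolute Jacobian $J$, let $t$, and with it $\zeta=\sum t_i(v_i,-1)$, vary as well. The map $(v,t)\mapsto(u_1,\dots,u_d,\zeta)$ has absolute Jacobian $\prod t_i^d$. The map $(v,t)\mapsto(v,\zeta)$ has absolute Jacobian $d!\,|T|$. Hence
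\[
J=\frac{\prod_{i=0}^d t_i^d}{d!\,|T|}.
\]
Now let $v\in U\cap X_\psi^{d+1}$. By \eqref{expansion}, $\Psi$ has a second order expansion at $\Theta(v)$, with
\[
\nabla\Psi(\Theta(v))=\big(P(v_i)-P(v_0)\big)_{1\le i\le d}.
\]
The pull-back of its Hessian by the differential of $\Theta$ is the quadratic form $\sum_{i=0}^d t_i\sca{\nabla^2\psi(v_i)\dot v_i,\dot v_i}$. Therefore $J^2\det\nabla^2\Psi=\prod t_i^d f(v_i)$, that is,
\[
J\,\det\nabla^2\Psi(\Theta(v))=d!\,|T|\prod_{i=0}^d f(v_i).
\]
In particular $\Theta(v)\in X_\Psi$. We conclude by applying \eqref{mccann} to $\Psi$ and $G=\one_{D^d}$, and substituting $u=\Theta(v)$.
\end{proof}

\begin{rmk}
A simplex may have many translates with all their vertices on the graph. The corresponding simplices of slopes have disjoint interiors, so the point $y$ selects at most one of them.
\end{rmk}

\section{A weighted selection theorem.}\label{sec:selection}

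To apply Lemma \ref{star}, we need a random point $y$ which often lies in $T$ when $v_1,\dots,v_d$ are drawn from a subset $B$ of a given set $A$. The law of $y$ may depend on $A$ but not on $B$. This is akin to the selection lemmas and weak $\varepsilon$-nets of discrete geometry \cite{Barany,ABFK}. The difference is that each simplex is counted with its volume, and this allows a smaller exponent. We put
\[
j=\lfloor d/2\rfloor+1.
\]

\begin{prop}\label{selection}
There is $\theta\in[2,j+1)$, depending only on $d$, with the following property. For every bounded Borel set $A\subset\R^d$ of positive measure, there is a probability measure $\rho$ on $\R^d$ such that for every Borel set $B\subset A$ and every $v_0\in\R^d$,
\[
\int_{B^d}|T|\,\rho(T)\,dv_1\cdots dv_d\ \ge\ c\left(\frac{|B|}{|A|}\right)^{d+\theta}|A|^{d+1}.
\]
\end{prop}

\subsection{Three estimates for random simplices.}
Let $\Sigma=[w_0,\dots,w_d]$, and let $F_i$ be the convex hull of all its vertices except $w_i$. Define
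\[
\delta(y,\Sigma)=\min_i\big|[y,F_i]\big|\quad\text{if }y\in\Sigma,\qquad \delta(y,\Sigma)=0\quad\text{otherwise}.
\]
For $y\in\Sigma$ this is $|\Sigma|$ times the least barycentric coordinate of $y$. It is a continuous function of $(y,w_0,\dots,w_d)$. For every $v_0\in\R^d$,
\begin{equation}\label{apex}
\delta(y,\Sigma)\le\sum_{i=0}^d\big|[v_0,F_i]\big|\ \one_{[v_0,F_i]}(y).
\end{equation}
This is clear if $y=v_0$. If $y\ne v_0$ is interior to $\Sigma$, the half-line from $v_0$ through $y$ meets some $F_i$ beyond $y$, and then $[y,F_i]\subset[v_0,F_i]$.

In this section all sets $B$ are bounded Borel sets of positive measure, and $m_B$ is the uniform probability measure on $B$. Put
\[
\Phi_B(y)=\E\,\delta(y,\Sigma),
\]
where the vertices of $\Sigma$ are independent with law $m_B$. Let $\rho_{i,B}$ be the law of $s_1z_1+\dots+s_iz_i$, where the $z$'s are independent with law $m_B$, and $s$ is independent of them and uniform on $\{s\ge0,\ s_1+\dots+s_i=1\}$. Finally, let
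\[
W_i(B)=\int\Phi_B\,d\rho_{i,B}.
\]
Under affine maps $W_i$ transforms like a volume. If $B'\subset B\subset A$, then
\begin{equation}\label{subset}
\int\Phi_B\,d\rho_{i,A}\ge\left(\frac{|B'|}{|B|}\right)^{d+1}\left(\frac{|B'|}{|A|}\right)^{i}W_i(B').
\end{equation}

We estimate $W_i$ for $i=d+1$, $i=j$ and $i=1$. We shall use the following fact: the part of the unit ball $B_2^d$ within distance $t$ of a hyperplane is contained in an ellipsoid of volume $2^{d/2}\,t\,|B_2^d|$.

\begin{lem}\label{sparse}
Let $\Lambda(B)$ be the infimum of the volumes of the ellipsoids $\El$ with $m_B(\El)\ge1/2$. Then $W_{d+1}(B)\ge c\,\Lambda(B)$.
\end{lem}

\begin{proof}
For $k\ge1$ let $\Lambda_k=\inf\{|\El|:\ m_B(\El)\ge1-2^{-k}\}$. This sequence is positive, non-decreasing and bounded. Put $N=4^{d+1}$ and let $k$ be the first index with $\Lambda_{k+1}\le N\Lambda_k$. Then $\Lambda_k\ge N^{k-1}\Lambda(B)$. Choose an ellipsoid $\El$ with
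\[
m_B(\El)\ge1-2^{-k-1},\qquad \Lambda_k\le|\El|\le2N\Lambda_k.
\]
By affine invariance we may assume that $\El=B_2^d$.

Fix $t=t(d)>0$ with $2^{d/2+1}Nt<1$. The part of $\El$ within distance $t$ of a hyperplane lies in an ellipsoid of volume less than $\Lambda_k$. Its $m_B$-measure is thus less than $1-2^{-k}$, and the rest of $\El$ has measure at least $2^{-k-1}$.

Call $\Sigma$ good if $\Sigma\subset\El$ and $|\Sigma|\ge t^d/d!$. Choosing the vertices one after the other, we see that $\Sigma$ is good with probability at least $2^{-(k+1)(d+1)}$. Let $\Sigma'$ be the image of $\Sigma$ under the homothety of ratio $1/2$ about its centroid, and put
\[
G(y)=\mathbb P\big(\Sigma\text{ is good and }y\in\Sigma'\big).
\]
Then $G$ vanishes outside $\El$ and $\int G\ge c\,2^{-k(d+1)}$. On $\Sigma'$ the barycentric coordinates are at least $\frac1{2(d+1)}$, so $\Phi_B\ge cG$. The density of $\rho_{d+1,B}$ is $\E[\one_\Sigma/|\Sigma|]\ge G/|\El|$. By the Cauchy--Schwarz inequality,
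\[
W_{d+1}(B)\ge c\int G^2\ge c\,N^{-k}\,|\El|\ge c\,\Lambda(B).\qedhere
\]
\end{proof}

\begin{lem}\label{radon}
Let $\gamma>0$ and let $B$ be contained in an ellipsoid $\El$. Assume that $m_B(\El')\le2\,(|\El'|/|\El|)^\gamma$ for every ellipsoid $\El'$. Then $W_j(B)\ge c_\gamma|\El|$.
\end{lem}

\begin{proof}
We may assume that $\El=B_2^d$. The $t$-neighborhood of any hyperplane then has $m_B$-measure at most $2(2^{d/2}t)^\gamma$. Let $N=d+1+j$ and draw independent points $w_1,\dots,w_N$ from $m_B$. If $t=t(d,\gamma)$ is small, then with probability at least $1/2$ each point is at distance more than $t$ from the affine hull of any $d$ or fewer earlier points. In that case $w=(w_1,\dots,w_N)$ belongs to the compact set $\mathcal K\subset(B_2^d)^N$ of configurations in which any $d+1$ points span a simplex of volume at least $t^d/d!$.

Consider the continuous function
\[
H(w)=\sum_\pi\int\delta\Big(\sum_{i=1}^j s_iw_{\pi(i)},\ [w_{\pi(j+1)},\dots,w_{\pi(N)}]\Big)\,ds,
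\]
where $\pi$ runs over the permutations of $\{1,\dots,N\}$ and $ds$ is the uniform probability measure on the standard simplex. We have $\E H=N!\,W_j(B)$. So it suffices to show that $H>0$ on $\mathcal K$.

Let $w\in\mathcal K$. By Radon's theorem, $w_1,\dots,w_{d+2}$ split into two sets $I$ and $J$, with $\#I\le j$, whose convex hulls have a common point $y$. By general position, $y$ is in the relative interior of both hulls. There are $j-1$ unused points. Add $\#I-1$ of them to $J$ and the others to $I$. This gives disjoint sets $J'$ and $I'$, of $d+1$ and $j$ points respectively.

Let $z$ be interior to $[J']$. Since $I\cup J$ spans $\R^d$ affinely, we can write $z-y=a+b$, with $a$ parallel to $[I]$ and $b$ parallel to $[J]$. For small $\varepsilon>0$, the point
\[
y+\varepsilon a=(1-\varepsilon)\Big(y-\frac{\varepsilon}{1-\varepsilon}\,b\Big)+\varepsilon z
\]
belongs to $[I]$ and to the interior of $[J']$. Thus $[I']$ meets the interior of $[J']$, and the corresponding term of $H(w)$ is positive.
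\end{proof}

\begin{lem}\label{dense}
There is $a=a(d)\ge1$ such that, whenever $B$ is contained in an ellipsoid $\El$,
\[
W_1(B)\ge c\,\big(|B|/|\El|\big)^a\,|\El|.
\]
\end{lem}

\begin{proof}
We may assume that $\El$ is the ball inscribed in $[0,1]^d$. Put $b=|B|$, and let $L$ be the least integer greater than $4d(d+1)/b$. Cut the cube into $L^d$ equal cubical cells. Call a cell $Q$ heavy if $|B\cap Q|\ge b|Q|/2$. There are at least $bL^d/2$ heavy cells, and each has $m_B$-measure at least $L^{-d}/2$.

In every row of cells parallel to a coordinate axis, mark the first $d+1$ and the last $d+1$ heavy cells. At most $2d(d+1)L^{d-1}<bL^d/2$ cells are marked, so some heavy cell $Q$ is not marked. For each $i\le d$ and each sign, there is then a heavy cell $Q_{\pm i}$ which is the translate of $Q$ by at least $d+1$ steps in the direction $\pm e_i$.

Let $y\in Q$ and $w_{\pm i}\in Q_{\pm i}$. Given $e\ne0$, choose $i$ such that $|\sca{e,e_i}|=\|e\|_\infty$. For the appropriate sign,
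\[
\sca{w_{\pm i}-y,e}\ge\big((d+1)-d\big)\,\|e\|_\infty/L>0.
\]
Hence $y$ is in the convex hull of the $2d$ points $w_{\pm i}$.

Now draw $y$ and the $w_{\pm i}$ independently from $m_B$. They fall in the prescribed cells with probability at least $(L^{-d}/2)^{2d+1}$, and we condition on this event. Almost surely the points are in general position, and $y$ lies in a simplex $\Sigma$ spanned by $d+1$ of the $w_{\pm i}$. The probability that $y$ is within distance $r$ of a given hyperplane is at most $CrL/b$. So for $r=cb/L$, with probability at least $1/2$, the point $y$ is at distance at least $r$ from all the hyperplanes spanned by the $w_{\pm i}$. Then $\Sigma$ contains the ball of center $y$ and radius $r$, and $\delta(y,\Sigma)\ge c\,r^{d+1}$. Summing over the possible simplices, we obtain
\[
\binom{2d}{d+1}W_1(B)\ge c\,L^{-d(2d+1)}\,(b/L)^{d+1}.
\]
As $L\le C/b$, the lemma follows.
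\end{proof}

\subsection{Choice of the measure.}

\begin{proof}[Proof of Proposition \ref{selection}]
By homogeneity we may assume that $|A|=1$. We take
\[
\rho=\tfrac13\big(\rho_{1,A}+\rho_{j,A}+\rho_{d+1,A}\big).
\]
Let $\beta=|B|>0$. Integrating \eqref{apex}, we see that it is enough to prove
\begin{equation}\label{goal}
\int\Phi_B\,d\rho\ge c\,\beta^\theta.
\end{equation}
If $\Lambda(B)\ge\beta^{-(d+1)}$, then \eqref{subset} with $B'=B$ and Lemma \ref{sparse} give $\int\Phi_B\,d\rho\ge c$, and we are done.

Assume that $\Lambda(B)<\beta^{-(d+1)}$. We extract a well distributed part of $B$ by a familiar device (compare \cite{Christ}). Let $0<\gamma<1$, to be chosen below. The supremum of $|B\cap\El|/|\El|^\gamma$ over all ellipsoids is finite, and it is at least $\frac12\beta\Lambda(B)^{-\gamma}$. Choose $\El$ for which the ratio is at least half of this supremum, and put
\[
B'=B\cap\El,\qquad \beta'=|B'|,\qquad \lambda=\beta'/|\El|.
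\]
Then $B'$ and $\El$ satisfy the hypothesis of Lemma \ref{radon}. Moreover,
\[
(\beta')^{1-\gamma}\ge\frac{\beta'}{|\El|^\gamma}\ge\frac14\,\beta^{1+(d+1)\gamma}.
\]
So $\beta'\ge c_\gamma\beta^{1+\varepsilon}$, where $\varepsilon=(d+2)\gamma/(1-\gamma)$. By \eqref{subset} and Lemmas \ref{radon} and \ref{dense},
\[
\int\Phi_B\,d\rho\ge c_\gamma\left(\frac{\beta'}{\beta}\right)^{d+1}\max\Big\{(\beta')^{j+1}\lambda^{-1},\ (\beta')^2\lambda^{a-1}\Big\}.
\]
The maximum is at least the geometric mean with weights $1-1/a$ and $1/a$, in which $\lambda$ cancels. This mean equals $(\beta')^{j+1-(j-1)/a}$. Hence \eqref{goal} holds with the exponent
\[
\varepsilon(d+1)+(1+\varepsilon)\Big(j+1-\frac{j-1}{a}\Big).
\]
Since $j\ge2$, this is less than $j+1$ for a small enough $\gamma=\gamma(d)$. Finally $\beta\le1$ and $j+1>2$, so we may increase the exponent, if necessary, to have $\theta\ge2$.
\end{proof}

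\section{The restriction inequality.}\label{sec:restriction}

\subsection{A convolution inequality.}
We return to the setting of Section \ref{sec:change}. For a Borel subset $A$ of the graph of $\varphi$, let $\sigma_A$ be the restriction of $\sigma$ to $A$. With $\theta$ as in Proposition \ref{selection}, put
\[
\alpha=d+\theta,\qquad r_0=\frac{\alpha}{d},\qquad \tau=\frac{d+2}{d}.
\]
If $d\ge3$, then $\theta<j+1\le d$. So $1<r_0<2$ whenever $n\ge4$.

\begin{theo}\label{conv}
The measure $\sigma_A*\widetilde\sigma_A$ has a density $g_A$, and for every $r\in(r_0,\infty)$,
\[
\|g_A\|_{L^{r'}(\R^n)}\le C_r\ \sigma(A)^{2-\tau/r},
\]
where $C_r$ depends only on $r$ and $d$.
\end{theo}

\begin{proof}
Let $M=\sigma(A)$. For $k\in\mathbb Z$ put
\[
A_k=\big\{v\in X_\psi:\ P(v)\in A,\ \ 2^k\le f(v)^{\frac1{d+2}}<2^{k+1}\big\},\qquad M_k=\omega(A_k),
\]
and let $\sigma_k$ be the image under $P$ of the restriction of $\omega$ to $A_k$. By \eqref{dual}, $\sigma_A=\sum\sigma_k$ and $M=\sum M_k$.

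Fix a Borel set $D\subset\R^n$ and integers $k\ge l$ with $M_l>0$. For $v_0\in A_k$ let
\[
B(v_0)=\{v\in A_l:\ P(v)-P(v_0)\in D\},\qquad \beta(v_0)=\frac{|B(v_0)|}{|A_l|}.
\]
On $A_l$ the density of $\omega$ is between $2^{l(d+1)}$ and $2^{(l+1)(d+1)}$. Hence
\begin{equation}\label{degree}
\sigma_l*\widetilde\sigma_k(D)=\int_{A_k}\omega\big(B(v_0)\big)\,d\omega(v_0)\le CM_l\int_{A_k}\beta\,d\omega.
\end{equation}
Let $\rho$ be the measure that Proposition \ref{selection} associates with $A_l$. We integrate the inequality of Lemma \ref{star} with respect to $d\rho(y)$, and keep only $v_0\in A_k$ and $v_1,\dots,v_d\in A_l$. Since $f\,dv\ge2^k\,d\omega$ on $A_k$ and $f\ge2^{l(d+2)}$ on $A_l$, we get
\[
c\ 2^k\,2^{ld(d+2)}\,|A_l|^{d+1}\int_{A_k}\beta^\alpha\,d\omega\le|D|^d.
\]
Now $|A_l|\ge c\,2^{-l(d+1)}M_l$ and $d(d+2)-(d+1)^2=-1$. Therefore
\[
\int_{A_k}\beta^\alpha\,d\omega\le C\,2^{l-k}\,M_l^{-(d+1)}\,|D|^d.
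\]
With \eqref{degree} and H\"older's inequality, this gives
\[
\sigma_l*\widetilde\sigma_k(D)\le C\,2^{-\frac{k-l}\alpha}\,M_k^{1-\frac1\alpha}\,M_l^{1-\frac{d+1}\alpha}\,|D|^{\frac1{r_0}}.
\]
The same bound holds for $\sigma_k*\widetilde\sigma_l(D)=\sigma_l*\widetilde\sigma_k(-D)$.

Since $\alpha\ge d+2$, the exponents of $M_k$ and $M_l$ are positive, and their sum $b=2-\tau/r_0$ is at least $1$. So the product of these two powers is at most $M_k^b+M_l^b$, and $\sum M_k^b\le M^b$. Summing over $k$ and $l$, we obtain
\[
\sigma_A*\widetilde\sigma_A(D)\le C\,M^{2-\tau/r_0}\,|D|^{1/r_0}.
\]
Thus $\sigma_A*\widetilde\sigma_A$ has a density, whose weak $L^{r_0'}$ norm is at most $CM^{2-\tau/r_0}$. Its $L^1$ norm is $M^2$. The theorem follows by interpolating between these two bounds, with weight $r_0/r$ on the first.
\end{proof}

\subsection{From convolution to restriction.}

\begin{proof}[Proof of Theorem \ref{main}]
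As explained in Section \ref{sec:change}, we may work on a graph. Define $s$ by $1/s=1-\tau/4$, so that $1<s<2$ and $s'=4\,\frac{n-1}{n+1}$. We shall prove that
\begin{equation}\label{extension}
\|\widehat{F\sigma}\|_{L^4(\R^n)}\le C\,\|F\|_{L^s(\sigma)}.
\end{equation}
By duality this is the case $p=4/3$ of the theorem. The case $p=1$ is trivial, and the others follow from the Riesz--Thorin theorem.

For $i\in\mathbb Z$ put
\[
a_i=\inf\big\{t>0:\ \sigma(|F|>t)\le2^i\big\},\qquad E_i=\{a_{i+1}<|F|\le a_i\},\qquad F_i=F\one_{E_i}.
\]
Then $F=\sum F_i$ almost everywhere and $\sigma(E_i)\le2^{i+1}$. The numbers $b_i=2^{i/s}a_i$ satisfy $\sum b_i^s\le2\|F\|_s^s$.

The function $|\widehat{F_i\sigma}|^2$ is the Fourier transform of $F_i\sigma*\widetilde{F_i\sigma}$. This measure has a density bounded in modulus by $a_i^2g_{E_i}$, and $g_{E_i}\in L^2$ because $r_0<2$. Fix $r=r(d)\in(r_0,2)$. Theorem \ref{conv} applies both to $r$ and to $r'$. For $i\ge k$, Plancherel's theorem and H\"older's inequality give
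\begin{align*}
\big\|\widehat{F_i\sigma}\,\widehat{F_k\sigma}\big\|_2^2
&\le a_i^2a_k^2\,\|g_{E_i}\|_{r'}\,\|g_{E_k}\|_{r}\\
&\le C\,a_i^2a_k^2\ 2^{i(2-\tau/r)}\,2^{k(2-\tau/r')}
= C\,b_i^2\,b_k^2\ 2^{-2\eta(i-k)},
\end{align*}
where $2\eta=\tau(1/r-1/2)>0$. Consequently, since $s\le2$,
\[
\|\widehat{F\sigma}\|_4^2\le\sum_{i,k}\big\|\widehat{F_i\sigma}\,\widehat{F_k\sigma}\big\|_2
\le C\sum_{i,k}2^{-\eta|i-k|}b_ib_k\le C\sum_i b_i^2\le C\,\|F\|_s^2.\qedhere
\]
\end{proof}

\begin{rmk}
(i) For $n=3$ we only have $r_0<5/2$. Theorem \ref{conv} and the Hausdorff--Young inequality give $\|\widehat{\sigma_A}\|_{2r}\le C_r\,\sigma(A)^{1-1/r}$ for $r>\max(r_0,2)$. By Marcinkiewicz interpolation, \eqref{restriction} then holds for all convex surfaces in $\R^3$ when $1\le p\le5/4$.

(ii) The Fourier transform enters the proof only through Plancherel's theorem applied to a convolution square. This is why the method stops at $p=4/3$.
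\end{rmk}

\subsection{Geometric consequences.}
By duality, Theorem \ref{main} gives \eqref{extension} on every convex hypersurface. This yields a local form of the affine isoperimetric inequality.

\begin{cor}\label{sumset}
Let $n\ge4$ and let $A$ be a compact subset of a convex hypersurface $S\subset\R^n$. Then
\[
|A+A|\ge c\ \sigma_S(A)^{\frac{n+1}{n-1}}.
\]
\end{cor}

\begin{proof}
The measure $\sigma_A*\sigma_A$ has mass $\sigma_S(A)^2$ and is supported in $A+A$. By the Cauchy--Schwarz inequality, Plancherel's theorem and \eqref{extension},
\[
\sigma_S(A)^4\le|A+A|\,\|\widehat{\sigma_A}\|_4^4\le C\,|A+A|\,\sigma_S(A)^{4/s}.
\]
It remains to note that $4-4/s=\frac{n+1}{n-1}$.
\end{proof}

If $A$ is the boundary of a convex body $K$, then $A+A\subset2K$, and we recover the classical inequality up to a constant.

Our last result shows that the measure in Theorem \ref{main} cannot be improved. Condition (ii) below is Oberlin's curvature condition. Its relation to affine surface area is known for smooth hypersurfaces \cite{Oberlin03} and for convex curves \cite{Fraccaroli}.

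\begin{cor}\label{characterization}
Let $n\ge4$, $1<p\le4/3$ and $q=\frac{n-1}{n+1}p'$. For a Borel measure $\mu$ on a convex hypersurface $S\subset\R^n$, the following are equivalent.
\begin{enumerate}
\item[(i)] There is $C_1$ such that $\|\widehat g\|_{L^q(\mu)}\le C_1\|g\|_p$ for all Schwartz functions $g$.
\item[(ii)] There is $C_2$ such that $\mu(R\cap S)\le C_2|R|^{\frac{n-1}{n+1}}$ for all parallelepipeds $R$.
\item[(iii)] There is $C_3$ such that $\mu\le C_3\,\sigma_S$.
\end{enumerate}
\end{cor}

\begin{proof}
Theorem \ref{main} shows that (iii) implies (i). To pass from (i) to (ii), take for $\widehat g$ an affine image of a fixed bump function, equal to $1$ on $R$. Then $\|g\|_p$ is a fixed multiple of $|R|^{1/p'}$.

Assume (ii), normalized so that $C_2=1$. Statement (iii) is local, so we may work on the graph of a convex function $\varphi$ over an open convex set $V\subset\R^d$. Let $\nu$ be the projection of $\mu$ to $V$, and let $\Delta\varphi$ be the distributional Laplacian of $\varphi$, a Radon measure. If the closed ball $B(x,2r)$ lies in $V$, there is an affine function $\ell$ such that
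\[
0\le\varphi-\ell\le C\,r^{2-d}\,\Delta\varphi\big(B(x,2r)\big)\qquad\text{on }B(x,r).
\]
By mollification it suffices to check this for smooth $\varphi$, with $\ell$ tangent at $x$. The function $u=\varphi-\ell$ is non-negative and subharmonic. So on $B(x,r)$ it is at most $C$ times its mean over $\partial B(x,2r)$. On that sphere, convexity bounds $u$ by $2r$ times its radial derivative, and the divergence theorem gives the claim. Hence, by (ii),
\[
\nu\big(B(x,r)\big)\le C\,(r^d)^{\frac2{d+2}}\,\Delta\varphi\big(B(x,2r)\big)^{\frac d{d+2}}.
\]

Let $N\subset V$ be a compact set with $|N|=0$. Cover it by balls of radius $r$ centered at the points of a maximal $r$-separated subset of $N$. The doubled balls have bounded overlap, so H\"older's inequality gives
\[
\nu(N)\le C\,|N+rB_2^d|^{\frac2{d+2}}\ \Delta\varphi\big(N+2rB_2^d\big)^{\frac d{d+2}}.
\]
The right hand side tends to $0$ with $r$. Thus $\nu$ has a density $w$.

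Let $x$ be a Lebesgue point of $w$ at which $\varphi$ has a second order expansion, with affine part $\ell$. For $\varepsilon>0$ put $Q=\nabla^2\varphi(x)+\varepsilon\,\mathrm{Id}$ and $\El_r=\{z:\sca{Q(z-x),z-x}\le r^2\}$. For small $r$ we have $0\le\varphi-\ell\le r^2$ on $\El_r$. By (ii),
\[
\frac{\nu(\El_r)}{|\El_r|}\le C\left(\frac{r^d}{|\El_r|}\right)^{\frac2{d+2}}\le C\,(\det Q)^{\frac1{d+2}}.
\]
Letting $r$ and then $\varepsilon$ tend to $0$, we get $w\le C(\det\nabla^2\varphi)^{\frac1{d+2}}$ almost everywhere. This is (iii).
\end{proof}

\end{document}
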